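# The weight part of Serre's conjecture for GL(2) without the Taylor–Wiles hypothesis

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Throughout, $p>2$, $F$ is a totally real field, and $\bar\rho:G_F\to \mathrm{GL}_2(\overline{\mathbb F}_p)$ is continuous, irreducible and modular. For $v\mid p$ put $W_v=W^{\rm explicit}(\bar\rho|_{G_v})$, as in [GLS].

Let $D/F$ be a quaternion algebra split at all places above $p$ and at no more than one infinite place. Call $\bar\rho$ *compatible* with $D$ if it has a local lift of discrete series type at each finite place where $D$ ramifies. This is necessary for $\bar\rho$ to be modular for $D$ in any weight.

**Best previous results.** Gee, Liu and Savitt [GLS] proved that $W^{\rm explicit}=W^{\rm BT}=W^{\rm cris}$. Together with work of Barnet-Lamb–Gee–Geraghty, Gee–Kisin and Newton, this gives the weight conjecture of Buzzard–Diamond–Jarvis, Schein and Gee under the following hypothesis.

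> **(TW)** $\bar\rho|_{G_{F(\zeta_p)}}$ is irreducible, and if $p=5$ its projective image is not $A_5$.

Later work treated weight elimination for $p=2$ (X. Wang), explicit descriptions of the weights (Dembélé–Diamond–Roberts, Calegari–Emerton–Gee–Mavrides, Bartlett–Steinmetz), their geometry [CEGS], and generic cases in higher rank (Le–Le Hung–Levin–Morra).

Without (TW), the conjecture is known for classical modular forms (Gross, Edixhoven, Coleman–Voloch). There are also modularity lifting theorems without (TW) in special situations:

- nearly ordinary lifts (Skinner–Wiles);
- $\bar\rho$ induced from a totally real subfield of $F(\zeta_p)$ (Thorne);
- the exceptional case at $p=5$ (Khare–Thorne);
- certain fields in which $p$ splits completely (Pan).

To my knowledge, (TW) has not been removed from the weight conjecture for general $F$. This survey and the references are from memory.

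**What is new.** We remove (TW) entirely.

**Theorem A.** *Let $p>2$, and let $\bar\rho$ be irreducible, modular and compatible with $D$. Then $\bar\rho$ is modular for $D$ of weight $\otimes_{v\mid p}\sigma_v$ if and only if $\sigma_v\in W_v$ for all $v\mid p$.*

There is no further condition on the image of $\bar\rho$, on the ramification of $p$, or on the weight. In particular, the theorem applies to every totally odd irreducible representation induced from the quadratic subextension of $F(\zeta_p)/F$. These are automatically modular and all violate (TW). The prime $2$ is not treated.

The main ingredient is a new lifting theorem. Call a finite place $v$ *trivial* if $\bar\rho$ and the mod $p$ cyclotomic character are trivial on $G_v$. Let $S$ be a finite set of finite places containing those above $p$ and those where $\bar\rho$ ramifies. Let $P$ be a finite set of trivial places outside $S$. Let $R(S,P,\tau)$ classify the deformations with fixed determinant that are unramified outside $S\cup P$, Steinberg at $P$, and potentially Barsotti–Tate of type $\tau_v$ at each $v\mid p$. These conditions are made precise in §2.

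**Theorem B.** *Suppose that $|P|>[F:\mathbb Q]$, that each $\tau_v$ is supercuspidal, and that $R(S,P,\tau)$ has a modular point. Then $R(S,P,\tau)$ is finite over $\mathbb Z_p$ and all its $\overline{\mathbb Q}_p$-points are modular.*

**Method and credit.** We use the Skinner–Wiles strategy of patching at one-dimensional primes and spreading modularity by connectedness. In place of their Hida families we use an already patched deformation space, whose dimension is large because it involves many Taylor–Wiles primes. Kummer theory lets us choose these primes so that the Steinberg conditions exclude the relevant dihedral points. We then patch a second time.

The use of Steinberg places to control a bad locus comes from Thorne's work on residually reducible representations. Patching with ultrafilters is due to Scholze, and Pan used it at one-dimensional primes. We also use Taylor's Ihara avoidance. Theorem A follows by a multiplicity count in the spirit of Kisin and Gee–Kisin.

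## 2. Conventions and quoted results

Let $\mathcal O$ be the ring of integers of a finite extension of $\mathbb Q_p$, enlarged when necessary, with uniformiser $\varpi$ and residue field $\mathbb F$. Put $d=[F:\mathbb Q]$. As in [GLS], the cyclotomic character $\varepsilon$ has Hodge–Tate weight $1$, and uniformisers correspond to geometric Frobenius elements.

Let $\psi$ be the Teichmüller lift of $\bar\varepsilon^{-1}\det\bar\rho$. Except in §6, **all lifts have determinant $\psi\varepsilon$**. Since $p$ is odd, results stated without fixed determinant transfer to this setting by twisting.

A *modular lift* is a lift $\rho_\pi$, where $\pi$ is cuspidal of parallel weight two with central character $\psi$. At every finite place, $\rho_\pi|_{G_v}$ corresponds to $\pi_v\otimes|\det|^{1/2}$.

A *Taylor–Wiles place* is a place $v\nmid p$ where $\bar\rho$ is unramified, $q_v\equiv1\pmod p$, and $\bar\rho(\mathrm{Frob}_v)$ has distinct eigenvalues. Such places exist by the next lemma.

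**Lemma 2.1.** *There is $g_0\in G_{F(\mu_{p^\infty})}$ such that $\bar\rho(g_0)$ has distinct eigenvalues.*

*Proof.* The restriction of $\bar\rho$ to this normal subgroup is semisimple. If $g_0$ did not exist, its projective image would be a $p$-group, hence trivial. Then $\bar\rho$ would have cyclic projective image and would be reducible. ∎

### 2.1. Local rings

Let $R_v^\square$ be the local lifting ring. We quote the following facts.

**(L1)** Let $v\mid p$, and let $\tau$ be an inertial type with determinant $\psi|_{I_v}$. Henniart's representation $\sigma(\tau)$ of $K_v=\mathrm{GL}_2(\mathcal O_{F_v})$ occurs in a generic $\pi_v$ exactly when $\pi_v$ has type $\tau$ and zero monodromy, and then it occurs once [H].

The quotient $R_v^\tau$ for potentially crystalline lifts of type $\tau$ and Hodge–Tate weights $\{0,1\}$ is reduced and $\mathcal O$-flat. It is zero or equidimensional of dimension $4+[F_v:\mathbb Q_p]$ [K2]. There are effective cycles $\mathcal C_\sigma$, indexed by Serre weights with central character $\bar\psi$, such that
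$$Z(R_v^\tau/\varpi)=\sum_\sigma[\bar\sigma(\tau):\sigma]\,\mathcal C_\sigma,\qquad \mathcal C_\sigma\ne0\iff\sigma\in W_v. \tag{1}$$
The first formula is the geometric Breuil–Mézard theorem for potentially Barsotti–Tate representations ([GK], [EG, §5.5]; see also [CEGS]). The second is the equality $W^{\rm BT}=W^{\rm explicit}$ of [GLS]. Both hold for every local residual representation.

**(L2)** Let $v\mid p$ be trivial. The reduced flat quotient $R_v^{\rm no}$ for non-ordinary Barsotti–Tate lifts is geometrically integral if nonzero ([K1, §2.5], [G1]). If $\pi_v$ is unramified, then $\rho_\pi|_{G_v}$ is non-ordinary exactly when the $T_v$-eigenvalue is a non-unit.

**(L3)** For $v\nmid p$, the ring $R_v^\square$ is reduced, flat and equidimensional of dimension $4$ [Sh]. Only finitely many inertial types occur on it. A point corresponding to a generic $\pi_v$ is smooth and satisfies $H^0(G_v,\mathrm{ad}^0\rho(1))=0$. Two such points on the same component have the same inertial type, including monodromy [BLGGT, §1.3].

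**(L4)** At a Taylor–Wiles place every lift is a sum of two tame characters, and $R_v^\square\cong\mathcal O[\Delta_v][[a,b,c]]$. Here $\Delta_v$ is the $p$-part of $k_v^\times$.

**(L5)** Let $v\nmid p$ be trivial, let $\gamma$ generate tame inertia, and fix a primitive $p$-th root of unity $\zeta$. For $\star\in\{1,\zeta\}$, let $R_v^\star$ be the quotient on which $\operatorname{tr}\rho(\gamma)=\star+\star^{-1}$. Then $R_v^1/\varpi=R_v^\zeta/\varpi$. Moreover $\operatorname{Spec}R_v^\zeta$ is geometrically irreducible of dimension $4$, with generic point of characteristic zero [T, Prop. 3.1].

For $v$ as in (L5), let $\phi$ be an arithmetic Frobenius and write $\rho(\phi)=1+X$, $\rho(\gamma)=1+Y$. Define an affine $\mathcal O$-scheme $\mathcal Y_v$ by
$$\operatorname{tr}X=q_v-1,\qquad \operatorname{tr}Y=0,\qquad \text{all $2\times2$ minors of }(X\,|\,Y)\text{ vanish}.$$
These equations give $Y^2=YX=0$ and $XY=(q_v-1)Y$, and hence the tame relation. So the completion of $\mathcal Y_v$ at the origin of its special fibre defines a quotient $R_v^{\rm St}$ of $R_v^\square$. This is our Steinberg condition. Let $R_v^{\rm ur}$ be the unramified quotient, which is formally smooth.

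**Lemma 2.2.** *The scheme $\mathcal Y_v$ is flat over $\mathcal O$, with geometrically normal fibres of dimension $3$. Over $R_v^{\rm St}$ we have $\operatorname{tr}\rho=1+\varepsilon$. Finally, $\operatorname{Spec}R_v^1=\operatorname{Spec}R_v^{\rm ur}\cup\operatorname{Spec}R_v^{\rm St}$, and the two special fibres meet in dimension $2$.*

*Proof.* Away from $X=Y=0$, the image of $(X\,|\,Y)$ is a line, on which $X$ acts by $q_v-1$ and $Y$ by $0$. This locus is therefore open in an affine plane bundle over $\mathbb P^1$.

The scheme of $2\times4$ matrices of rank at most one is flat, with Cohen–Macaulay fibres of dimension $5$. The two trace equations thus form a regular sequence on each fibre. Flatness follows, and normality follows from Serre's criterion. The trace identity can now be checked on characteristic zero points, where it is clear.

At a field-valued point of $R_v^1$ with $Y\neq0$, Frobenius preserves $\operatorname{im}Y$ and has eigenvalues $q_v\beta,\beta$, with $\beta^2=1$. Residual triviality forces $\beta=1$, so the point is Steinberg. The two special fibres meet in the locus where $Y=0$ and $X$ is nilpotent. ∎

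A modular lift is Steinberg at such a $v$ exactly when $\pi_v$ is ramified and has an Iwahori-fixed vector.

### 2.2. Global rings

Let $T\subseteq S'$ be finite sets of finite places containing those above $p$, with $\bar\rho$ unramified outside $S'$. The $T$-framed deformation ring of $G_{F,S'}$ is a power series ring over the unframed one, in $4|T|-1$ *framing variables*. By [K3, §4.1] it has a presentation
$$\Big(\widehat\bigotimes_{v\in T}R_v^\square\Big)[[x_1,\dots,x_s]]/(f_1,\dots,f_r),\qquad s-r=|T|-1-d-\nu. \tag{2}$$
Here $\nu$ is the dimension of the cokernel of $H^2(G_{F,S'},\mathrm{ad}^0\bar\rho)\to\bigoplus_{v\in T}H^2(G_v,\mathrm{ad}^0\bar\rho)$. By Poitou–Tate duality, $\nu=0$ if $T\ne S'$. In all cases $\nu\le h^0(G_F,\mathrm{ad}^0\bar\rho(1))\le1$.

If $F'/F$ is finite and $\bar\rho|_{G_{F'}}$ is irreducible, restriction induces a finite map of deformation rings [BLGGT, Lem. 1.2.3]. If moreover $F'$ is totally real and $F'/F$ is a tower of cyclic extensions, a lift is modular over $F$ if and only if it is modular over $F'$.

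We also use the theorem of Newton and Thorne [NT]: *if $\pi$ is not CM, then $H^1_f(F,\mathrm{ad}^0\rho_\pi)=0$.* It has no residual hypothesis.

### 2.3. Automorphic forms

If $D$ is definite, let $i=0$ and let $\mathcal X$ be a point. Otherwise let $i=1$ and $\mathcal X=\mathbb C\setminus\mathbb R$. Put $Z=(\mathbb A_F^\infty)^\times$ and $K_p=\prod_{v\mid p}K_v$. For a compact open subgroup $U=K_pU^p$, consider the orbifold
$$\mathrm{Sh}_U=D^\times\backslash\big(\mathcal X\times(D\otimes\mathbb A_F^\infty)^\times\big)/UZ.$$
Let $V$ be a smooth representation of $UZ$, finite free over $\mathcal O$ or $\mathbb F$, on which $Z$ acts by $\psi$. Unless stated otherwise, $U^p$ acts trivially. Put
$$H(U,V)=H^i(\mathrm{Sh}_U,V^\vee)_{\mathfrak m},$$
where $\mathfrak m$ is the maximal ideal of the unramified Hecke algebra attached to $\bar\rho$. Then $\bar\rho$ is *modular for $D$ of weight $\sigma$* if $H(U,\sigma)\neq0$ for some $U$. Not fixing the central character gives the same notion, by Hochschild–Serre.

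Call $U$ *small* if no group $(D^\times\cap gUZg^{-1})/F^\times$ has an element of order $p$. Such an element would have a primitive $p$-th root of unity as its eigenvalue ratio. So $U$ is small if it is the pro-$v$ Iwahori subgroup at some $v\nmid p$, or if $D$ ramifies at a place with $q_v\equiv1\pmod p$.

For small $U$ the functor $H(U,-)$ is exact, because cohomology in the other degrees is Eisenstein. For a lattice $V$, the module $H(U,V)$ is free over $\mathcal O$ with reduction $H(U,V/\varpi)$, and
$$H(U,V)\otimes\overline{\mathbb Q}_p\cong\bigoplus_{\pi}\operatorname{Hom}_U(V,\pi^{D,\infty})^{\oplus2^i}. \tag{3}$$
The sum runs over modular lifts. Here $\pi^D$ is the Jacquet–Langlands transfer, or zero if there is none.

## 3. Proof of Theorem B

### 3.1. Base change

By [CHT, Lem. 4.1.2], there is a solvable totally real extension of $F$ which preserves the image of $\bar\rho$ and in which $P$ splits completely, such that:

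- all places above $S$ are trivial;
- the types $\tau_v$ become trivial;
- all inertial types occurring at the other places of $S$ become trivial, apart from monodromy.

Next take a tower of totally real quadratic extensions preserving the image of $\bar\rho$, in which places above $P$ split and places above $S$ are inert. Each step doubles the positive integer $|P|-d$ and leaves $|S|$ unchanged.

A lift of supercuspidal type is not potentially ordinary. Indeed, the ordinary line would be unique, hence $G_v$-stable, and the Weil–Deligne representation would be reducible.

Rename the new field $F$, and let $\Sigma$ be the set of places in $S$ not above $p$. We now have $d$ and $|P|$ even, every place of $T=S\sqcup P$ trivial, and
$$|P|\ge d+3|S|+3. \tag{4}$$
For $\star\in\{1,\zeta\}$ put
$$A_S^\star=\Big(\widehat\bigotimes_{v\mid p}R_v^{\rm no}\Big)\widehat\otimes\Big(\widehat\bigotimes_{v\in\Sigma}R_v^\star\Big),\qquad A^\star=A_S^\star\,\widehat\otimes\,\widehat\bigotimes_{w\in P}R_w^{\rm St}.$$
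The ring $A^\star$ is equidimensional of dimension $1+3|T|+d$. The spectra of $A_S^\zeta$ and $A^\zeta$ are irreducible, since completed tensor products preserve geometric integrality [BLGHT, Lem. 3.3].

Let $R^\star$ be the global deformation ring with these local conditions, unramified outside $T$. The ring $R^1$ has a modular point. By §2.2, it suffices to prove that $R^1$ is finite over $\mathcal O$ and that all its points are modular.

### 3.2. Patched rings

In this section we use the definite quaternion algebra whose finite ramified places are those in $P$. Every level is then small.

Take maximal level outside $\Sigma$ and Iwahori level at $\Sigma$. For $\star=\zeta$, let the Iwahori subgroup at $v\in\Sigma$ act through the character of order $p$ of the ratio of the diagonal entries that matches $R_v^\zeta$. Localise also at the ideal generated by $\mathfrak m$ and the $T_v$ for $v\mid p$. We obtain $R^\star$-modules $M^\star$, finite free over $\mathcal O$, with $M^1/\varpi=M^\zeta/\varpi\neq0$.

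Let $Q_0$ be a finite set of Taylor–Wiles places, with a Frobenius eigenvalue chosen at each. Let $R^\star_{Q_0}$ be the $T$-framed ring allowing ramification at $Q_0$, and write $z$ for the framing variables. The usual construction [G2, §5] gives an $R^\star_{Q_0}$-module $M^\star_{Q_0}$, finite free over $\mathcal O[\prod_{v\in Q_0}\Delta_v][[z]]$. Taking $\Delta_v$-coinvariants removes $v$ from $Q_0$, for both the ring and the module. These facts use only the irreducibility of $\bar\rho$ and the smallness of the level.

Fix a nonprincipal ultrafilter on the positive integers. "Most $N$" refers to this ultrafilter, and $\prod'$ denotes the ultraproduct. A *family* $Q$ of size $n$ is a sequence of ordered sets $Q_N$ of $n$ Taylor–Wiles places, defined for most $N$, whose norms tend $p$-adically to $1$ along the ultrafilter. Put
$$R_Q^\star=\varprojlim_k{\prod_N}'R^\star_{Q_N}/\mathfrak m_N^k,\qquad M_Q^\star=\varprojlim_k{\prod_N}'M^\star_{Q_N}/\mathfrak m_N^k,$$
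where $\mathfrak m_N$ is the maximal ideal of $R^\star_{Q_N}$.

The embedding dimensions are bounded, so we can write $R^\star_{Q_N}=C/I_N$ for one complete Noetherian local ring $C$. Then $R_Q^\star=C/I$, where for each $k$ the ideals $I$ and $I_N$ agree modulo $\mathfrak m_C^k$ for most $N$. If each $I_N$ has $r$ generators, their limits in the compact ring $C$ generate $I$.

The following properties pass to the limit.

- **(P1)** $M_Q^\star$ is nonzero and finite free over $\Lambda_Q=\mathcal O[[z,y_1,\dots,y_n]]$, which acts through $R_Q^\star$. Put $\delta_Q=\dim\Lambda_Q=4|T|+n$.
- **(P2)** If $Q\subset Q'$, killing the additional $y_j$ turns $(R^\star_{Q'},M^\star_{Q'})$ into $(R_Q^\star,M_Q^\star)$. Killing $z$ and all the $y_j$ gives $(R^\star,M^\star)$.
- **(P3)** The objects for $\star=1$ and $\star=\zeta$ agree modulo $\varpi$.

**Lemma 3.1.** *Every component of $\operatorname{Spec}R_Q^\star$ has dimension at least $\delta_Q-1$. If the components of $\operatorname{Spec}R_Q^\zeta$ are partitioned into two nonempty sets, their unions meet in dimension at least $\delta_Q-2$.*

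*Proof.* Framing also at $Q_N$ adds $4n$ variables. By (2) and (L4), the resulting ring is a quotient of a power series ring over $A^\star$ in $4n+s$ variables. The relations are the $n$ elements $(1+y_v)^{|\Delta_v|}-1$ and $r$ others, where $s-r\ge|T|+n-d-2$. We may take $s$ and $r$ independent of $N$.

The first $n$ relations tend to zero. So a power series ring over $R_Q^\star$ in $4n$ variables is cut out by $r$ equations in $A^\star[[x_1,\dots,x_{4n+s}]]$, and
$$\dim A^\star+4n+s-r\ge\delta_Q+4n-1.$$
Krull's theorem gives the first assertion. The second follows from Grothendieck's connectedness theorem [SGA2, XIII, 2.1]: a quotient of a complete local domain of dimension $c$ by $r$ elements is connected in dimension $c-r-1$. ∎

### 3.3. Choice of the first family

**Lemma 3.2.** *There are a family $Q$ of size $|P|$ and an integer $a$ such that the following holds for most $N$. Suppose $\bar\rho$ is induced from a quadratic extension $L/F$, with conjugation $c$. Let $\lambda$ be a character of $G_L$ with values in a finite abelian $p$-group. If $\lambda^c=\lambda^{-1}$, and $\lambda$ is unramified outside $Q_N$ and locally trivial above $P$, then $\lambda^{p^a}=1$.*

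*Proof.* Let $M$ be the field cut out by $\bar\rho$. Every such $L$ lies in $M$. We choose all places of $Q_N$ with Frobenius conjugate to $g_0$ in $\mathrm{Gal}(M(\mu_{p^N})/F)$.

If $g_0\notin G_L$, each $v\in Q_N$ is inert in $L$. On inertia at $v$ we then have $\lambda^{q_v+1}=1$, so $\lambda$ is unramified. Its order is bounded by the class number of $L$.

At most one $L$ has $g_0\in G_L$. Indeed, the quadratic character of each $L$ occurs in $\mathrm{ad}^0\bar\rho$, where $g_0$ fixes only a line. Suppose there is such an $L$, and let $h$ be its class number.

Write $P=\{w_1,\dots,w_n\}$. These places split in $L$. Choose $\tilde w_j\mid w_j$ and a generator $\beta_j$ of $\tilde w_j^h$, and put $\alpha_j=\beta_j/\beta_j^c$. The $\alpha_j$ define a Kummer homomorphism
$$\kappa:G_{L(\mu_{p^\infty})}\to\mathbb Z_p(1)^n.$$
Their classes in $H^1(M,\mathbb Q_p(1))$ are independent, as their valuations show, and restriction to $M(\mu_{p^\infty})$ is injective. Hence $\kappa(G_{M(\mu_{p^\infty})})$ is open. We can therefore choose $g_1,\dots,g_n\in g_0G_{M(\mu_{p^\infty})}$ such that the $\kappa(g_j)$ span a lattice of finite index $p^b$.

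By Chebotarev, choose places $\tilde v_{j,N}$ of $L$ with arithmetic Frobenius $g_j$ in $M(\mu_{p^N},\alpha_1^{1/p^N},\dots,\alpha_n^{1/p^N})$. Take them of degree one over distinct places of $F$ outside $T$, and let $Q_N$ consist of the places below them.

Let $C_N$ be the $p$-part of the quotient of $\prod_jk(\tilde v_{j,N})^\times$ by the images of $\alpha_1,\dots,\alpha_n$. The power residue symbols show that $p^b$ kills $C_N/p^N$. For $N>b$ it therefore kills $C_N$.

Global reciprocity for $\beta_l$, together with $\lambda^c=\lambda^{-1}$, gives $\prod_j\lambda_{\tilde v_{j,N}}(\alpha_l)=1$. So the product of the inertial characters of $\lambda$ at these places factors through $C_N$. Thus $\lambda^{p^b}$ is everywhere unramified, and $\lambda^{p^bh}=1$. ∎

Fix this family $Q$ from now on.

### 3.4. Test points

A *test point* is a local $\mathcal O$-algebra map $x:R_Q^\star\to\mathbb F'[[t]]$, with $\mathbb F'/\mathbb F$ finite, which kills $\varpi$, the framing variables and the maximal ideal of $A_S^\star$, but does not kill the maximal ideal of $R_Q^\star$. By (P3), this notion does not depend on $\star$.

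**Lemma 3.3.** *Every closed subset of $\operatorname{Spec}R_Q^\star$ of dimension at least $\delta_Q-2$ contains the kernel of a test point.*

*Proof.* Cut by $\varpi$, the $4|T|-1$ framing variables, and a system of $3|S|+d$ parameters of $A_S^\star/\varpi$. By (4), the remaining dimension is at least $|P|-2-3|S|-d\ge1$. Take a one-dimensional integral quotient and normalise it. ∎

Fix a test point $x$. Unramified extension of $\mathcal O$ commutes with our constructions and is faithfully flat, so we may assume $\mathbb F'=\mathbb F$. Put $B=\mathbb F[[t]]$, $B_k=B/t^k$ and $\mathcal K=\mathbb F((t))$.

For each $k$ and most $N$, the point $x$ gives a representation $\rho_{N,k}:G_{F,T\cup Q_N}\to\mathrm{GL}_2(B_k)$, compatibly in $k$. These define a representation of the abstract group $\mathcal G=\prod_NG_F$:
$$\rho_x:\mathcal G\to\mathrm{GL}_2(B),\qquad \rho_x((g_N))\equiv\rho_{N,k}(g_N)\pmod{t^k}\ \text{ for most }N.$$
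The ultralimit is a surjective homomorphism $\mathcal G\to G_F$. Through it we regard $\bar\rho$ and $\varepsilon$ as representations of $\mathcal G$. Let $\mathcal N\subset\mathcal G$ be their common kernel.

An identity valid on all of $\mathcal G$ holds modulo $t^k$ on all of $G_F$ for most $N$. Otherwise we could choose a counterexample $g_N$ for most $N$.

**Lemma 3.4.** *The representation $\rho_x|_{\mathcal N}$ is absolutely irreducible over $\mathcal K$.*

*Proof.* The unframed deformation rings are generated by traces, by Carayol's lemma. Since $x$ does not kill the maximal ideal, some trace of $\rho_x$ lies outside $\mathbb F$.

The representation $\rho_x$ is absolutely irreducible because $\bar\rho$ is. If the lemma fails, Clifford theory leaves two cases.

*Case 1: $\mathcal N$ acts by scalars.* These scalars have square $1$ and reduce to $1$, so they are trivial. The group $\ker\bar\rho$ is central modulo $\mathcal N$, so it also acts by scalars, and hence trivially. Then $\rho_x$ has finite image and all its traces lie in $\mathbb F$, a contradiction.

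*Case 2: $\rho_x$ is induced from a subgroup of index two containing $\mathcal N$.* The group $\mathcal G/\mathcal N=\mathrm{Gal}(M(\mu_{p^\infty})/F)$ has an open pro-$p$ subgroup. So the subgroup of index two is the preimage of $G_L$ for a quadratic extension $L/F$.

The trace of $\rho_x$ vanishes off this subgroup. By Carayol's lemma, $\rho_{N,k}$ is isomorphic to its twist by the quadratic character of $L$, for most $N$. Diagonalising the intertwiner gives
$$\bar\rho=\operatorname{Ind}\bar\theta,\qquad\rho_{N,k}\cong\operatorname{Ind}(\bar\theta\lambda),\qquad\lambda:G_L\to1+tB_k.$$
The determinant condition gives $\lambda^c=\lambda^{-1}$. The character $\lambda$ is locally trivial above $S$, by the definition of a test point. Above $P$, Lemma 2.2 gives $\lambda+\lambda^{-1}=2$. Hence $(\lambda-1)^2=0$ there, and so $\lambda^p=1$ there.

Lemma 3.2, applied to $\lambda^p$, now gives $(\lambda-1)^{p^{a+1}}=0$ in $B_k$ on all of $G_L$. Thus $\operatorname{tr}\rho_x\equiv\operatorname{tr}\bar\rho$ modulo $t^{\lfloor k/p^{a+1}\rfloor}$ for every $k$. This is again a contradiction. ∎

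Let $\mathfrak g=\mathrm{ad}^0\rho_x$ and $\mathfrak g_{N,k}=\mathrm{ad}^0\rho_{N,k}$. View $g_0$ as a constant sequence in $\mathcal G$.

**Lemma 3.5.** *Let $c:\mathcal G\to\mathfrak g(1)\otimes\mathcal K$ be a cocycle with $\operatorname{tr}(c(g)\rho_x(g))=0$ for all $g\in g_0\mathcal N$. Then $c$ is a coboundary.*

*Proof.* Let $u^2=0$. On $\ker\varepsilon$, the formula $\tilde\rho=(1+uc)\rho_x$ defines a representation over $\mathcal K[u]$. Its trace on $g_0\mathcal N$ lies in $\mathcal K$.

By Lemma 3.4, $\rho_x(\mathcal N)$ spans $M_2(\mathcal K)$. So some $g\in g_0\mathcal N$ has $\operatorname{tr}\rho_x(g)\ne0$. For $h\in\mathcal N$ we have $\det\tilde\rho(h)=1$, and therefore
$$\operatorname{tr}\tilde\rho(g)\operatorname{tr}\tilde\rho(h)=\operatorname{tr}\tilde\rho(gh)+\operatorname{tr}\tilde\rho(gh^{-1})\in\mathcal K.$$
Hence $\tilde\rho$ and $\rho_x$ have the same trace on $\mathcal N$. By Carayol's lemma, $c|_{\mathcal N}$ is a coboundary. Since $(\mathfrak g\otimes\mathcal K)^{\mathcal N}=0$, inflation–restriction finishes the proof. ∎

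### 3.5. The second patching

For a family $Q'\supset Q$ put
$$\mathrm{Sel}_{N,k}=\ker\Big(H^1(G_{F,T\cup Q'_N},\mathfrak g_{N,k}(1))\to\bigoplus_{v\in Q'_N}H^1(G_v,\mathfrak g_{N,k}(1))\Big).$$

**Lemma 3.6.** *There are $Q'\supset Q$ and a constant $C_0$ such that, for each $k$, the length of $\mathrm{Sel}_{N,k}$ is at most $C_0$ for most $N$.*

*Proof.* For $j=1,2$ put
$$H^j_k={\prod_N}'H^j(G_{F,T\cup Q_N},\mathfrak g_{N,k}(1)),\qquad H^j=\varprojlim_kH^j_k.$$
Each $H_k^j$ is finite. For $j=k=1$ this follows by restricting to inertia at $Q_N$. The other cases follow from the Euler characteristic formula and dévissage.

Passing to the limit in the long exact sequences gives an exact sequence
$$H^1\xrightarrow{t^k}H^1\to H^1_k\to H^2\xrightarrow{t^k}H^2\to H^2_k.$$
By the compact form of Nakayama's lemma, $H^1$ and $H^2$ are finitely generated over $B$. Hence the cokernel of $H^1/t^k\hookrightarrow H^1_k$ has length bounded independently of $k$.

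The same limit applied to cocycles gives a module that injects into $Z^1(\mathcal G,\mathfrak g(1))$. Its quotient by the coboundaries is $H^1$. For $g\in g_0\mathcal N$, the formula $\ell_g(c)=\operatorname{tr}(c(g)\rho_x(g))$ defines compatible linear maps $H^1\to B$ and $H^1_k\to B_k$.

By Lemma 3.5, there are finitely many elements $g^{(1)},\dots,g^{(m)}\in g_0\mathcal N$ whose functionals have torsion common kernel on $H^1$. The kernel of the resulting map $H^1_k\to B_k^m$ then has length bounded independently of $k$.

For each $N$, consider the finite Galois extension cut out by $\mu_{p^N}$, by those $\rho_{N,k}$ with $k\le N$ that are defined, and by all cocycles $G_{F,T\cup Q_N}\to\mathfrak g_{N,k}(1)$ for those $k$. Choose $m$ distinct new places with Frobenius elements $g_N^{(1)},\dots,g_N^{(m)}$ in this extension. Adding them to $Q_N$ defines a family $Q'$.

A class in $\mathrm{Sel}_{N,k}$ is unramified at the new places and is killed by the corresponding functionals. So $\prod'_N\mathrm{Sel}_{N,k}$ lies in the kernel of $H^1_k\to B_k^m$. ∎

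**Lemma 3.7.** *Let $A_0$ be a complete Noetherian local $\mathcal O$-domain with residue field $\mathbb F$. Let $\mathcal Y/\mathcal O$ be flat of finite type with geometrically normal fibres, and let $y\in\mathcal Y(\mathbb F)$. Put $C=A_0\widehat\otimes\widehat{\mathcal O}_{\mathcal Y,y}$. If $\mathfrak Q\supset\mathfrak m_{A_0}C$ is a prime with residue field $\mathbb F((t))$, then $\widehat{C_{\mathfrak Q}}$ is a domain.*

*Proof.* The normalisation $A_0'$ of $A_0$ is finite and local. The scheme $\mathcal Y_{A_0'}$ is normal. By excellence, so are $C\otimes_{A_0}A_0'$ and $\widehat{C_{\mathfrak Q}}\otimes_{A_0}A_0'$. The last ring is local, since $\mathbb F$ is algebraically closed in $\mathbb F((t))$. It is therefore a domain, and it contains $\widehat{C_{\mathfrak Q}}$ by flatness. ∎

**Proposition 3.8.** *If $\ker x\in\operatorname{Supp}M_Q^\zeta$, then for both values of $\star$, every prime of $R_Q^\star$ contained in $\ker x$ lies in $\operatorname{Supp}M_Q^\star$.*

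*Proof.* Take $Q'$ as in Lemma 3.6, and put $s=|T|-1-d+|Q'|$. Extend $x$ by $t\mapsto t$ to surjections $R^\star_{Q'}[[t]]\to B$ and $A^\star[[t]]\to B$. Call their kernels $\mathfrak P$ and $\mathfrak Q$.

*Step 1: the $B$-module $\Omega=\mathfrak P/(\mathfrak P^2,\mathfrak Q)$ has rank at most $s$.*

For most $N$, the module $\operatorname{Hom}_B(\Omega,B_k)$ classifies first-order $T$-framed deformations of $\rho_{N,k}$ that are unramified outside $T\cup Q'_N$ and have constant local lifts at $T$. Its length is
$$h^1_T+\sum_{v\in T}h^0(G_v,\mathfrak g_{N,k})+(|T|-1)k,$$
where $h^1_T$ is the length of the group of classes locally trivial at $T$.

Apply the Greenberg–Wiles formula to $h^1_T$. The terms at $T$ cancel. Each real place contributes $-k$, and each place of $Q'_N$ contributes $k$. The length is therefore
$$sk+\operatorname{length}\mathrm{Sel}_{N,k}-h^0(G_F,\mathfrak g_{N,k}(1))\le sk+C_0.$$
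Letting $k\to\infty$ proves the claim.

*Step 2: comparison of dimensions.*

Let $\widehat A^\star$, $\widehat R^\star$, $\widehat M^\star$ be the completed localisations of $A^\star[[t]]$, $R^\star_{Q'}[[t]]$, $M^\star_{Q'}[[t]]$ at these primes. Step 1 gives surjections
$$C^\star:=\widehat A^\star[[X_1,\dots,X_s]]\twoheadrightarrow\widehat R^\star,$$
which we choose to agree modulo $\varpi$. We have $\dim C^\star=\dim A^\star+s=\delta_{Q'}$.

By the hypothesis, (P2) and (P3), $\widehat M^\star\neq0$. By (P1) it is Cohen–Macaulay of dimension $\delta_{Q'}$. Its support is thus a nonempty union of components of $\operatorname{Spec}C^\star$.

*Step 3: every component occurs.*

Apply Lemma 3.7 with $A_0=(A_S^\zeta)_{\rm red}$ and $\mathcal Y=\mathbb A^1\times\prod_{w\in P}\mathcal Y_w$. It shows that $\operatorname{Spec}C^\zeta$ is irreducible, so $\widehat M^\zeta$ has full support. By (P3), $\operatorname{Supp}\widehat M^1$ contains $\operatorname{Spec}C^1/\varpi$.

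Now apply Lemma 3.7 with $A_0=\widehat\bigotimes_{v\mid p}R_v^{\rm no}$, including the factors at $\Sigma$ in $\mathcal Y$. With Lemma 2.2, it shows that the components of $\operatorname{Spec}C^1$ correspond to the choices of "unramified" or "Steinberg" at each $v\in\Sigma$.

Each component has special fibre of dimension $\delta_{Q'}-1$. Two distinct special fibres meet in smaller dimension, by Lemma 2.2. So no proper union of components contains $\operatorname{Spec}C^1/\varpi$, and $\widehat M^1$ has full support.

Finally, $\widehat R^\star$ is faithfully flat over the localisation of $R^\star_{Q'}$ at $\ker x$. So $M^\star_{Q'}$ has full support over that localisation, and (P2) gives the proposition. ∎

### 3.6. End of the proof

The support of $M_Q^\zeta$ has dimension $\delta_Q$. By Lemma 3.3 and Proposition 3.8, it contains a component of $\operatorname{Spec}R_Q^\zeta$.

Suppose it does not contain every component. By Lemmas 3.1 and 3.3, some test point lies both on a component contained in the support and on one that is not. This contradicts Proposition 3.8. Hence $M_Q^\zeta$ has full support.

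By the same two lemmas, every component of $\operatorname{Spec}R_Q^1$ contains a test point. Proposition 3.8 then shows that $M_Q^1$ has full support. By (P2), the annihilator of $M^1$ in $R^1$ is nilpotent. Thus $R^1$ is finite over $\mathcal O$ and all its $\overline{\mathbb Q}_p$-points are modular. This proves Theorem B. ∎

## 4. Types and level raising

We return to the original field $F$. For $v\mid p$, let $\mathsf G_v$ be the rational Grothendieck group of smooth finite-dimensional $\mathbb F$-representations of $K_v$ with central character $\bar\psi$.

**Lemma 4.1.** *There is a finite family $\mathcal T_v$ of types with determinant $\psi|_{I_v}$, containing a supercuspidal type $\tau_v^0$, such that:*

1. *every Serre weight with central character $\bar\psi$ occurs in $\bar\sigma(\tau_v^0)$;*
2. *the classes $[\bar\sigma(\tau)]$ for $\tau\in\mathcal T_v$ span $\mathsf G_v$;*
3. *their sum is a multiple of $[\bar\sigma(\tau_v^0)]$.*

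*Proof.* We use the standard descriptions of types in [H] and [BH]. Let $\mathfrak p$ be the maximal ideal of $\mathcal O_{F_v}$, let $k$ be its residue field, and let $k_2/k$ be quadratic.

Let $\tau_v^0$ be a simple supercuspidal type with the required central character. Then $\sigma(\tau_v^0)$ is induced from a character of $k^\times I_1$, where $I_1$ is the pro-$p$ Iwahori subgroup. Every Serre weight has an $I_1$-fixed vector, so Frobenius reciprocity gives assertion 1. The Brauer character of $\bar\sigma(\tau_v^0)$ is supported on the centre.

For each character $\chi=(\chi_1,\chi_2)$ of $(k^\times)^2$ extending the central character, include the principal series type $\chi_1\xi\oplus\chi_2\xi^{-1}$. Here $\xi$ has order $p$ and conductor $\mathfrak p^2$. The associated representation is induced from $K_0(\mathfrak p^2)$. Its Brauer character is $\chi(a,b)+\chi(b,a)$ on regular split elements, and zero on regular elliptic elements.

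For each character $\theta$ of $k_2^\times$ extending the central character, include the supercuspidal type induced from the following character of $k_2^\times\ltimes(1+\mathfrak pM_2)$. On $k_2^\times$ it is $\theta$. On $1+\mathfrak pM_2$ it is the character of $M_2(k)$ defined, through the trace pairing, by a nonzero element of $k_2$ of trace zero. The Brauer character of the induced representation is $\theta(a)+\theta(a^{q_v})$ on regular elliptic elements, and zero on regular split elements.

Fourier inversion on the two tori gives assertion 2. Summing over $\chi$ or over $\theta$ gives zero on all noncentral elements, which proves assertion 3. ∎

The next lemma uses the level-raising method of Ribet and Taylor.

**Lemma 4.2.** *Suppose $[F:\mathbb Q]$ is even. For every $n$ there is a modular lift of type $\tau^0=(\tau_v^0)_v$ that is Steinberg at $n$ trivial places. These places may be chosen in any set of density one.*

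*Proof.* Use the definite algebra split at all finite places, and a lattice $V\subset\bigotimes_v\sigma(\tau_v^0)$. Since $\bar\rho$ is modular, exactness gives $H(U,\sigma)\neq0$ for some small $U$ and some Serre weight $\sigma$. By Lemma 4.1, $H(U,V)\neq0$. This is the case $n=0$.

Suppose $\pi$ is Steinberg at $w_1,\dots,w_n$. Take a small $U$ of Iwahori level at these places, and an eigenform $f\in H(U,V)$ belonging to $\pi$ that is nonzero modulo $\varpi$. For any deformation $\rho$, let $\mathfrak b(\rho)$ be the product over $j$ of the ideals generated by the entries of $\rho(\gamma_{w_j})-1$. Choose $N$ with $\mathfrak b(\rho_\pi)\not\subset\varpi^N\mathcal O$.

Choose a place $w$ in the given set, outside the level, at which $\rho_\pi$ and $\varepsilon$ are trivial modulo $\varpi^N$. Put $\Pi=\left(\begin{smallmatrix}0&1\\ \varpi_w&0\end{smallmatrix}\right)$. The map
$$H(U,V)^2\to H(U_0(w),V),\qquad(f_1,f_2)\mapsto f_1+\Pi f_2,$$
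is injective modulo $\varpi$. Indeed, the components of an element of the kernel are $\mathrm{SL}_2(F_w)$-invariant, hence Eisenstein by strong approximation. Applying this to dual coefficients and taking adjoints shows that
$$(\mathrm{Tr},\mathrm{Tr}\circ\Pi):H(U_0(w),V)\to H(U,V)^2$$
is surjective. Its kernel $H^{\rm new}$ therefore commutes with reduction modulo $\varpi^N$, and it consists of forms that are Steinberg at $w$.

The form $f-\Pi f$ is nonzero modulo $\varpi$. Its two traces are $\pm(q_w+1-T_w)f$, which vanish modulo $\varpi^N$. So the unramified Hecke algebra $\mathbb T^{\rm new}$ of $H^{\rm new}$ has a map to $\mathcal O/\varpi^N$ under which its Galois representation becomes $\rho_\pi\bmod\varpi^N$.

Hence $\mathfrak b\neq0$ in the reduced flat ring $\mathbb T^{\rm new}$. Some eigenform in $H^{\rm new}$ is therefore ramified at every $w_j$. It is Steinberg at $w_1,\dots,w_n,w$. ∎

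**Corollary 4.3.** *For any $F$ and $S$, there is a nonempty finite set $P$ of trivial places outside $S$ such that $R(S,P,\tau^0)$ is finite over $\mathcal O$ and all its $\overline{\mathbb Q}_p$-points are modular.*

*Proof.* Choose a totally real quadratic extension $F_1/F$ that is split above $p$ and preserves the image of $\bar\rho$. Lemma 4.2 gives a modular lift over $F_1$ that is Steinberg at a set $P_1$ of more than $[F_1:\mathbb Q]$ trivial places. We take these places of degree one over $F$ and not above $S$. Let $P$ be the set of places below them.

Let $S_1$ consist of the places outside $P_1$ that lie above $S\cup P$ or at which this lift ramifies. Theorem B applies to $R(S_1,P_1,\tau^0)$ over $F_1$. Now use finiteness of restriction and cyclic descent. ∎

## 5. Every predicted weight is modular

Let $D$ be as in Theorem A. Let $S$ consist of the places above $p$ and the finite places where $D$ or $\bar\rho$ ramifies. Choose a Taylor–Wiles place $v_0\notin S$, and take $P$ from Corollary 4.3 applied to $S\cup\{v_0\}$. Put $T=S\cup P$ and $R^\tau=R(S\cup\{v_0\},P,\tau)$.

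We compare two linear functionals on $\mathsf G=\bigotimes_{v\mid p}\mathsf G_v$.

### 5.1. The automorphic functional

Let $v\in S$ with $v\nmid p$, and let $U_v\subset D_v^\times$ be a principal congruence subgroup. For generic $\pi_v$, the number $\dim(\pi_v^D)^{U_v}$ depends only on the inertial type with monodromy. This holds because $\pi_v$ is either a full principal series or is determined by that type up to unramified twist.

By (L3), this number has a constant value $m_v(C)$ at such points of each component $C$ of $\operatorname{Spec}R_v^\square$. Put $m_v(C)=0$ if $C$ has no such point. Choose $U_v$ so small that some $m_v(C)$ is positive. Where $D$ ramifies, this is possible by compatibility. Elsewhere we use the local component of a modular lift.

For $J\subseteq P$, let $U_J$ have these factors $U_v$, pro-$v_0$ Iwahori level at $v_0$, Iwahori level at $J$, and maximal level elsewhere. Each $U_J$ is small. By exactness,
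$$a(V)=\sum_{J\subseteq P}(-2)^{|P\setminus J|}\dim_{\mathbb F}H(U_J,V)$$
defines a linear functional on $\mathsf G$.

We evaluate it using (3). At $w\in P$ the local factor is $\dim\pi_w^{\rm Iw}-2\dim\pi_w^{K_w}$, which is $1$ if $\pi_w$ is Steinberg and $0$ otherwise. At $v_0$ the factor is $2$, by (L4). Therefore
$$a(\bar\sigma(\tau))=2^{i+1}\sum_\pi m(\pi),\qquad m(\pi)=\prod_{v\in S,\ v\nmid p}\dim(\pi_v^D)^{U_v}, \tag{5}$$
where $\pi$ runs over the modular points of $R^\tau$.

### 5.2. The Galois functional

Apply (2) with $S'=T\cup\{v_0\}$, so that $\nu=0$. Let $\mathbf f$ be the list of relations together with lifts of the framing variables. It is independent of $\tau$ and has
$$b=s+3|T|+d$$
elements.

Let $A^\tau$ be the completed tensor product of the rings $R_v^{\tau_v}$ for $v\mid p$, the rings $R_v^\square$ for the other $v\in S$, the rings $R_w^{\rm St}$ for $w\in P$, and $\mathcal O[[x_1,\dots,x_s]]$. It is zero or equidimensional of dimension $b+1$, and $R^\tau=A^\tau/(\mathbf f)$.

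By (1) and Lemma 4.1, $\operatorname{Spec}R_v^{\tau_v^0}/\varpi$ contains the support of every $\mathcal C_\sigma$. It therefore contains every $\operatorname{Spec}R_v^{\tau_v}/\varpi$. Since $R^{\tau^0}$ is finite over $\mathcal O$, so is every $R^\tau$.

For $v\in S$ with $v\nmid p$, put $N_v=\bigoplus_C\mathcal O(C)^{\oplus m_v(C)}$, where $\mathcal O(C)$ is the coordinate ring of the reduced component $C$. Let $N^p$ be the completed tensor product of these modules, the rings $R_w^{\rm St}$ for $w\in P$, and $\mathcal O[[x_1,\dots,x_s]]$. It is nonzero and $\mathcal O$-flat. Put
$$N^\tau=\Big(\widehat\bigotimes_{v\mid p}R_v^{\tau_v}\Big)\widehat\otimes N^p.$$

Write $\chi(\mathbf f;N)$ for the Euler characteristic of the Koszul complex. By Serre's theorem [Se, Ch. IV], it is additive on finite modules $N$ over a local ring for which $N/\mathbf fN$ has finite length. It is positive if $\dim N=b$ and zero if $\dim N<b$.

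For generic points $\mathfrak q_v$ of $\operatorname{Spec}R_v^{\tau_v^0}/\varpi$, the integer
$$\chi\Big(\mathbf f;\ \Big(\widehat\bigotimes_{v\mid p}R_v^\square/\mathfrak q_v\Big)\widehat\otimes N^p\Big)$$
is therefore defined and positive. Extend it multilinearly to tuples of cycles. Let $e(\otimes\sigma_v)$ be its value on $(\mathcal C_{\sigma_v})_v$, and extend $e$ linearly to $\mathsf G$. By (1),
$$e(\otimes\sigma_v)>0\iff\sigma_v\in W_v\text{ for all }v\mid p. \tag{6}$$

Filter each $R_v^{\tau_v}/\varpi$ with successive quotients of the form $R_v^\square/\mathfrak q$. Terms of lower dimension contribute zero, so (1) gives $e(\bar\sigma(\tau))=\chi(\mathbf f;N^\tau/\varpi)$. The module $N^\tau$ is $\mathcal O$-flat and its Koszul homology is finite over $\mathcal O$. Hence
$$e(\bar\sigma(\tau))=\sum_j(-1)^j\operatorname{rank}_{\mathcal O}H_j(\mathbf f;N^\tau)=\sum_y\deg(y)\,\chi(\mathbf f;N^\tau_y), \tag{7}$$
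where $y$ runs over $\operatorname{Spec}R^\tau[1/p]$. Every term in the last sum is nonnegative.

Suppose that $y$ corresponds to a modular lift $\rho_\pi$. Then $\pi$ has a Steinberg place, so it is not CM. The tangent space of $R^\tau[1/p]$ at $y$ lies in $H^1_f(F,\mathrm{ad}^0\rho_\pi)$: above $p$ the deformations are potentially crystalline, and elsewhere $H^1=H^1_f$ by (L3). This group vanishes by [NT].

Thus the $b$ elements $\mathbf f$ generate the maximal ideal of the $b$-dimensional ring $A^\tau_y$, so they form a regular system of parameters. By (L3), $N_y^\tau$ is free of rank $m(\pi)$ over $A^\tau_y$. Therefore
$$\chi(\mathbf f;N_y^\tau)=m(\pi). \tag{8}$$

### 5.3. Comparison

Put $\Delta=2^{i+1}e-a$. By (5), (7) and (8), we have $\Delta(\bar\sigma(\tau))\ge0$ for every $\tau$. Equality holds for $\tau^0$, since every point of $R^{\tau^0}$ is modular.

By Lemma 4.1(3), the sum of $\Delta(\bar\sigma(\tau))$ over $\tau\in\prod_v\mathcal T_v$ is a multiple of $\Delta(\bar\sigma(\tau^0))=0$. So every term vanishes. By Lemma 4.1(2), $\Delta=0$ on $\mathsf G$. That is,
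$$a(\sigma)=2^{i+1}e(\sigma)$$
for every Serre weight $\sigma$ with central character $\bar\psi$.

Suppose $\sigma_v\in W_v$ for all $v\mid p$. Then $\sigma$ has this central character, and $a(\sigma)>0$ by (6). Hence some $H(U_J,\sigma)$ is nonzero. This proves the "if" direction of Theorem A. ∎

## 6. Every modular weight is predicted

We pass to a unitary group, where every Serre weight lifts to an algebraic coefficient system. Comparisons of this kind go back to Deligne and Carayol, and Newton used them for Serre weights. We give the argument to show that it does not need (TW).

Let $0\ne\omega\in H(U,\sigma)$ be killed by $\mathfrak m$, and let $D^1$ be the group of elements of reduced norm one.

*Step 1: on some component of $\mathrm{Sh}_U$, the class $\omega$ stays nonzero on every congruence subgroup of $D^1$ at which it is defined.*

This is clear if $i=0$. Suppose $i=1$ and the claim fails. By Chevalley's theorem, a unit congruent to $1$ to sufficiently high level is the square of a unit congruent to $1$ to any prescribed level. So for a sufficiently small open normal $U''\subset U$, the arithmetic groups of level $U''$ lie, modulo the centre, in congruence subgroups of $D^1$ that kill $\omega$.

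Then $\omega$ dies on the finite Galois cover $D^\times\backslash(\mathcal X\times(D\otimes\mathbb A_F^\infty)^\times)/U''$. By Hochschild–Serre, the kernel of this pullback is a cohomology group of the covering group with coefficients in an $H^0$. It is therefore Eisenstein, which contradicts the irreducibility of $\bar\rho$.

By weak approximation, we may translate $\omega$ by an element trivial at $p$ so that the component in question is the identity component.

*Step 2: transfer to a unitary group.*

Choose a CM quadratic extension $L/F$, split above $p$, with $\bar\rho|_{G_L}$ irreducible. Since $\bar\psi$ is totally even, it extends to a finite-order mod $p$ Hecke character $\bar\eta$ of $L$. Consider the unitary group
$$G=\{(g,z)\in D^\times\times L^\times:\ \mathrm{Nrd}(g)=zz^c\}/\mathbb G_m.$$
Its derived group is $D^1$. At a split place $v=\tilde v\tilde v^c$, the map $(g,z)\mapsto g/z_{\tilde v}$ identifies $G(F_v)$ with $D_v^\times$.

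Pull $\omega$ back along $(g,z)\mapsto g$ and multiply by $\bar\eta(z)^{-1}$. This gives a class in degree $i$ on a locally symmetric space for $G$, of maximal level at $p$ and neat level away from $p$. It is nonzero by Step 1. Its weight is
$$\sigma'=\bigotimes_{v\mid p}\sigma_v\otimes(\bar\eta_{\tilde v^c}^{-1}\circ\det).$$
Its Hecke eigenvalues at almost all split places are those of the irreducible representation $\bar r=\bar\rho|_{G_L}\otimes(\bar\eta^c)^{-1}$.

*Step 3: lift to characteristic zero.*

Lift each factor $\det^b\otimes\operatorname{Sym}^{a-b}$ of $\sigma'_v$ using one embedding of $F_v$ above the corresponding embedding of $k_v$. Use the trivial representation at the other embeddings. This gives a lattice in an algebraic representation of $\operatorname{Res}_{F/\mathbb Q}G$ whose reduction is $\sigma'$.

Cohomology outside degree $i$ is Eisenstein. So the eigensystem of $\bar r$ lifts to an automorphic representation of $G$ of this algebraic weight, unramified at $p$.

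Take its base change to $\mathrm{GL}_2(\mathbb A_L)$. In rank two this is obtained by extending to $(D^\times\times L^\times)/\mathbb G_m$ and applying Jacquet–Langlands and quadratic base change (compare [R, Ch. 11]). The result is regular algebraic, conjugate self-dual and unramified above $p$. It is cuspidal because $\bar r$ is irreducible.

By [BLGGT, Thm. 2.1.1], its Galois representation is crystalline at $\tilde v$. In our normalisation, the Hodge–Tate weights are $\{b,a+1\}$ at the chosen embeddings and $\{0,1\}$ at the others. Twisting back by a crystalline character gives $\sigma_v\in W^{\rm cris}(\bar\rho|_{G_v})$, and this set equals $W_v$ by the local theorem of [GLS].

This completes the proof of Theorem A. ∎

## References

- [BH] C. Bushnell, G. Henniart, *The local Langlands conjecture for GL(2)*, Springer, 2006.
- [BLGGT] T. Barnet-Lamb, T. Gee, D. Geraghty, R. Taylor, *Potential automorphy and change of weight*, Ann. of Math. 179 (2014).
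- [BLGHT] T. Barnet-Lamb, D. Geraghty, M. Harris, R. Taylor, *A family of Calabi–Yau varieties and potential automorphy II*, Publ. RIMS 47 (2011).
- [CEGS] A. Caraiani, M. Emerton, T. Gee, D. Savitt, *The geometric Breuil–Mézard conjecture for two-dimensional potentially Barsotti–Tate Galois representations*, Algebra Number Theory 19 (2025).
- [CHT] L. Clozel, M. Harris, R. Taylor, *Automorphy for some l-adic lifts of automorphic mod l Galois representations*, Publ. Math. IHÉS 108 (2008).
- [EG] M. Emerton, T. Gee, *A geometric perspective on the Breuil–Mézard conjecture*, J. Inst. Math. Jussieu 13 (2014).
- [G1] T. Gee, *A modularity lifting theorem for weight two Hilbert modular forms*, Math. Res. Lett. 13 (2006).
- [G2] T. Gee, *Modularity lifting theorems*, Essential Number Theory 1 (2022).
- [GK] T. Gee, M. Kisin, *The Breuil–Mézard conjecture for potentially Barsotti–Tate representations*, Forum Math. Pi 2 (2014).
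- [GLS] T. Gee, T. Liu, D. Savitt, *The weight part of Serre's conjecture for GL(2)*, Forum Math. Pi 3 (2015).
- [H] G. Henniart, *Sur l'unicité des types pour GL₂*, appendix to Breuil–Mézard, Duke Math. J. 115 (2002).
- [K1] M. Kisin, *Moduli of finite flat group schemes, and modularity*, Ann. of Math. 170 (2009).
- [K2] M. Kisin, *Potentially semi-stable deformation rings*, J. Amer. Math. Soc. 21 (2008).
- [K3] M. Kisin, *Modularity of 2-dimensional Galois representations*, Current Developments in Mathematics 2005.
- [NT] J. Newton, J. Thorne, *Adjoint Selmer groups of automorphic Galois representations of unitary type*, J. Eur. Math. Soc. 25 (2023).
- [R] J. Rogawski, *Automorphic representations of unitary groups in three variables*, Princeton, 1990.
- [Se] J.-P. Serre, *Local Algebra*, Springer, 2000.
- [SGA2] A. Grothendieck, *Cohomologie locale des faisceaux cohérents et théorèmes de Lefschetz locaux et globaux*.
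- [Sh] J. Shotton, *The Breuil–Mézard conjecture when l ≠ p*, Duke Math. J. 167 (2018).
- [T] R. Taylor, *Automorphy for some l-adic lifts of automorphic mod l Galois representations II*, Publ. Math. IHÉS 108 (2008).
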